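\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Rem}[theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Pf}{\noindent{\bf Proof}. }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\title{Markov rectangles and ergodicity for the anisotropic Kepler problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the planar anisotropic Kepler problem at negative energy. For every sufficiently large mass ratio we prove Gutzwiller's conjecture that trajectories correspond one-to-one to their binary sequences. We also prove that the Poincar\'e map is Bernoulli and that the flow is ergodic with respect to the Liouville measure. Hyperbolicity comes from a cone field which survives arbitrarily close approaches to collision. To pass from the coding to ergodicity we use Cantor rectangles of admissible strings, following Jakobson and Simonelli \cite{JS}.
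\end{abstract}

\section{Introduction}

The anisotropic Kepler problem describes a particle in a Coulomb field whose mass in one direction is $\mu$ times its mass in the other. It models a donor electron in a semiconductor, and Gutzwiller used it as the test case for his trace formula, see \cite{G71}, \cite{G90}.

In \cite{G73} he assigned to each trajectory the sequence of signs of its crossings of the heavy axis. On numerical evidence he conjectured that this correspondence is one-to-one, and that the past and future sequences, read as binary numbers, are coordinates on the Poincar\'e section. The system has since been a standard example of a flow believed to be chaotic on the whole energy surface.

Trajectories with prescribed sequences were constructed, in the range $\mu>9/8$, by Gutzwiller \cite{G77} and Devaney \cite{D78}, see also \cite{CL}. These constructions do not exclude elliptic islands. We know of no value of $\mu$ for which uniqueness, ergodicity, or positivity of the metric entropy has been proved. Ergodic flows with Coulomb singularities are known for certain potentials on the torus, see \cite{Kn}, \cite{DL}.

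Here we prove uniqueness, ergodicity and positivity of the entropy for all sufficiently large $\mu$.

\begin{Rem}
A restriction stronger than $\mu>9/8$ appears to be necessary, since stable periodic orbits are observed numerically up to $\mu\approx1.75$, see \cite{CH}. We do not compute our threshold, and so we make no claim about the mass ratios of silicon and germanium.
\end{Rem}

The ergodic part of the proof rests on the idea of \cite{JS}. When a countable Markov partition is given but distortion is not controlled on its rectangles, one keeps only the strings in which every index is small compared with the contraction accumulated before it. These strings form Cantor rectangles of positive measure with bounded distortion. In our case the indices are the lengths of the blocks of equal signs, and they measure how close a trajectory comes to collision. Related Cantor sets, defined by the distance to singularities, appear in \cite{KS} and \cite{Y}.

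In \cite{JS} hyperbolicity is an assumption. Here it has to be proved, and the cone field of Proposition \ref{cone} is the main new ingredient. It makes the Poincar\'e map resemble the piecewise monotone map of the plane studied in \cite{D81}. We measure expansion with a quadratic form, as in \cite{W} and \cite{LW}.

\section{The model and the main theorems.}

\begin{enumerate}

\item {\bf Equations of motion.}

The Hamiltonian is $H=p_x^2/\mu+p_y^2-1/r$, where $r=\sqrt{x^2+y^2}$. Put $\ve=\mu^{-1/2}$, $p=\ve p_x$ and $v=p_y$. Then $H=p^2+v^2-1/r$ and
\begin{equation}\label{ode}
\dot x=2\ve p,\qquad \dot p=-\ve x/r^3,\qquad \dot y=2v,\qquad \dot v=-y/r^3 .
\end{equation}
For every $\sigma>0$ these equations are invariant under
\begin{equation}\label{scale}
(x,y,p,v,t)\mapsto(\sigma^2x,\ \sigma^2y,\ p/\sigma,\ v/\sigma,\ \sigma^3t),
\end{equation}
which divides $H$ by $\sigma^2$. So all negative energies are equivalent. We fix $H=-1$, and then $r\le1$. Trajectories are not continued through collisions.

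\item {\bf The Poincar\'e map.}

An {\it apex} is a point with $v=0$ and $y\ne0$. Since $\ddot y=-2y/r^3$ and $r\le 1$, every maximal time interval on which $y\neq0$ is bounded and contains exactly one apex. At each end of it the trajectory either collides or crosses the $x$-axis transversally.

We identify apexes which differ by the reflection $y\mapsto-y$. At an apex $1/r=1+p^2$, and we put
\[
X=x/r,\qquad p=\sinh\ell,\qquad \sigma=\cosh\ell=r^{-1/2},\qquad s=\tanh\ell .
\]
The apexes form the strip $M=\{z=(X,\ell):|X|<1\}$.

Let $x_1(z)$ be the abscissa at which the trajectory of $z$ next reaches the $x$-axis. Put $\Gamma=\{x_1=0\}$ and $M_\pm=\{\pm x_1>0\}$. Let $R(X,\ell)=(X,-\ell)$ be the time reversal. Passage to the next apex is an analytic diffeomorphism
\[
F:M\setminus\Gamma\to M\setminus R\Gamma,\qquad F^{-1}=RFR,\qquad F(-z)=-F(z).
\]
It preserves the form $dx\wedge dp=\sigma^{-1}dX\wedge d\ell$, whose total area is $2\pi$. We denote the normalized area by $m$.

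\item {\bf The coding.}

The {\it future word} of $z$ is $\omega_0\omega_1\ldots$, where $\omega_n=\sgn x_1(F^nz)$. If $F^nz\in\Gamma$, the word ends with $\omega_{n-1}$. In particular it is empty on $\Gamma$. The {\it past word} $\omega_{-1}\omega_{-2}\ldots$ of $z$ is the future word of $Rz$. A {\it block} of a word is a maximal string of equal signs. Gutzwiller's coordinates are
\[
G(z)=\big(g(Rz),\,g(z)\big),\qquad g(z)=\sum_{n\ge0}\omega_n2^{-n-1}.
\]
This sum identifies the words without an infinite block with the points of $(-1,1)$. Finite words correspond to dyadic rationals.

\item {\bf Statement of results.}

There is $\mu_0$ such that the following two theorems hold for all $\mu\ge\mu_0$.

\begin{theorem}\label{coding} {\bf (Gutzwiller's Conjecture)}
No past or future word has an infinite block, and $G$ is a homeomorphism of $M$ onto $(-1,1)^2$. Thus any two words without infinite blocks are the past and the future of exactly one apex. The map $F^n$ has exactly $2^n-2$ fixed points, and all of them are hyperbolic.
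\end{theorem}

\begin{theorem}\label{ergodic} {\bf (Ergodicity)}
The measure $G_*m$ is equivalent to the product of its marginals. The system $(F,m)$ has nonzero Lyapunov exponents and is isomorphic to a Bernoulli shift. On every surface of negative energy the flow is ergodic and has positive entropy with respect to the Liouville measure.
\end{theorem}

\end{enumerate}

\section{Invariant cones and Markov properties of the Poincar\'e map. Proof of Theorem \ref{coding}.}

In this section $\bar z=(\bar X,\bar\ell)=Fz$ and $\tau=\bar\sigma/\sigma$. We often apply (\ref{scale}) with $\sigma=\sigma(z)$, and call the result the {\it units of $z$}. In these units the apex and the energy are
\begin{equation}\label{units}
x=X,\quad y=\sqrt{1-X^2},\quad p=s,\quad v=0,\qquad E=s^2-1 .
\end{equation}
The trajectory reaches the axis at $\zeta=\sigma^2x_1$.

\begin{enumerate}

\item {\bf The action of the fast oscillation.}

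For $|X|\le1$ put
\[
j(X)=\frac2\pi\int_0^{\sqrt{1-X^2}}\Big(\frac1{\sqrt{X^2+y^2}}-1\Big)^{1/2}dy .
\]

\begin{Lem}\label{action}
The function $j$ is even and continuous, and $j(0)=1$. On $(0,1]$ it is analytic and
\[
\frac{1-X}{\sqrt2}\le j\le1-X,\qquad C^{-1}\le j''\le CX^{-3/2},\qquad |j'|\le CX^{-1/2}.
\]
\end{Lem}

\Pf Let $\psi(u)=\sqrt{(1+u)/(1+2u)}$. The substitution $\sqrt{X^2+y^2}=X+(1-X)t$ gives
\[
j(X)=\frac2\pi\,(1-X)\int_0^1\sqrt{\frac{1-t}t}\ \psi\Big(\frac X{(1-X)t}\Big)\,dt .
\]
The function $\psi$ is analytic on $[0,\infty]$ with values in $[2^{-1/2},1]$. This gives the claims about $j$ itself.

Next, $2(\log\psi)''=4(1+2u)^{-2}-(1+u)^{-2}>0$, so $\psi''>0$. At infinity $\sqrt2\,\psi=1+1/(4u)+\ldots$, so $\psi''$ is comparable to $(1+u)^{-3}$ on $[0,\infty)$. Therefore
\[
j''(X)=\frac2{\pi(1-X)^{3}}\int_0^1\sqrt{\frac{1-t}t}\ \psi''\Big(\frac X{(1-X)t}\Big)\frac{dt}{t^2}
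\]
is comparable to $\int_0^1\sqrt{t(1-t)}\,(X+(1-X)t)^{-3}dt$. The bounds for $j''$ follow from $(X+t)/2\le X+(1-X)t\le1$. The bound for $j'$ follows by integration. \done

\item {\bf The cones.}

Fix $0<\delta\le1/2$ such that $\delta X|j'|\le1/2$ and $\delta X^2j''\le1/2$ on $(0,1]$. Put
\[
\lambda(X)=\delta Xj(X).
\]
This is an odd $C^1$ function on $[-1,1]$, and $\lambda'(0)=\delta$. Consider the frame
\[
e_1=\partial_X,\qquad e_2=\partial_\ell-\lambda(X)s\,\partial_X .
\]
It is dual to the forms $\alpha=dX+\lambda s\,d\ell$ and $d\ell$. Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the matrix of $DF(z)$ in this frame. Its determinant is $\tau$. The matrix of $DF(z)$ in the frame $\sqrt\sigma e_1,\sqrt\sigma e_2$ is
\[
P(z)=\tau^{-1/2}\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad \det P=1,\qquad P(-z)=P(z).
\]

\begin{Prop}\label{cone}
For every sufficiently small $\ve>0$ there is $c_0>0$ such that on $M\setminus\Gamma$ all entries of $P$ are positive and
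\begin{equation}\label{strict}
P_{12}P_{21}\ge c_0(1-|X|)^2 .
\end{equation}
\end{Prop}

The proof occupies the next three items. We choose a small number $X_*<1/4$, then choose $\ve$ small depending on $X_*$, and treat the regions $|X|\ge X_*$ and $|X|<X_*$ separately.

\item {\bf The region $|X|\ge X_*$.}

By symmetry let $X\ge X_*$. Constants in this item depend on $X_*$.

Start from (\ref{units}) and divide $y$ and $v$ by $\sqrt{1-X^2}$. The equations and the initial data become analytic in $(X,s,\ve)$ near the compact set $[X_*,1]\times[-1,1]\times\{0\}$. For $\ve=0$ the variables $x,p$ are constant, and the next zero of the divided $v$ is simple. Hence for small $\ve$ we have $z\in M_+$, and $(\bar X,\bar s)$ is an analytic function of $(X,s,\ve)$ which equals $(X,s)$ for $\ve=0$.

The line $X=1$ corresponds to motion on the axis, and the lines $s=\pm1$ to zero energy. These lines are invariant, so the quotients $(1\pm\bar s)/(1\pm s)$ are analytic. It follows that
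\begin{equation}\label{regular}
\bar X=X+\ve f_1(X,s,\ve),\qquad \bar\ell=\ell+\ve f_2(X,s,\ve),\qquad f_1(1,s,\ve)=0,
\end{equation}
with $f_1,f_2$ analytic near the same compact set.

To find the first order terms return to the energy $-1$. The action between two apexes, with $x$ and $p$ frozen, is
\[
I(x,p)=\int\sqrt{1/r-1-p^2}\;dy=\pi j(X)/\sigma .
\]
By (\ref{ode}) the increments of $x$ and $p$ are $-\ve I_p$ and $\ve I_x$ to first order. Since $dx\wedge dp=\sigma^{-1}dX\wedge d\ell$, we get
\[
f_1(X,s,0)=\pi sj(X),\qquad f_2(X,s,0)=\pi j'(X).
\]

On functions of $(X,s)$ the field $e_2$ acts as $(1-s^2)\partial_s-\lambda s\,\partial_X$. Thus $a,d,\tau=1+O(\ve)$, and $c=\pi\ve j''+O(\ve^2)\ge\ve/C$. The remaining entry is
\[
b=e_2\bar X+\lambda(\bar X)\,\bar s\;e_2\bar\ell .
\]
It is analytic and vanishes for $\ve=0$ and for $X=1$. So $b=\ve(1-X)b_1(X,s,\ve)$ with $b_1$ analytic. Expanding in $\ve$ we find
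\begin{align*}
\pi^{-1}(1-X)\,b_1(X,s,0)&=(j+\lambda j')(1-s^2)+(\lambda'j-\lambda j'-\lambda^2j'')s^2\\
&=j(1+\delta Xj')(1-s^2)+\delta j^2(1-\delta X^2j'')s^2 .
\end{align*}
Put $\Delta=(1-X)+(1-s^2)$. By Lemma \ref{action} and the choice of $\delta$ we have $b_1(X,s,0)\ge\Delta/C$.

This bound degenerates at the corners $(1,\pm1)$, but so does the error. Indeed, on $s=\pm1$ we have $\bar s=s$ and
\[
b=s\big(\lambda(\bar X)-\lambda(X)\partial_X\bar X\big)+O((1-X)^2).
\]
Both $\lambda(X)$ and $1-\bar X$ vanish at $X=1$, so the linear terms in the bracket cancel. Hence $b_1(1,\pm1,\ve)=0$ for all $\ve$, and therefore $|\partial_\ve b_1|\le C\Delta$. For small $\ve$ we obtain $b\ge\ve(1-X)^2/C$. This proves Proposition \ref{cone} for $|X|\ge X_*$.

\item {\bf The fall towards the origin.}

In this item and the next, constants are absolute. The symbol $o(1)$ denotes a quantity which tends to zero with $X_*$ and $\ve$, uniformly in all other variables.

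Let $|X|\le2X_*$ and use the units of $z$. At the fixed energy $E$, consider the map which sends the values of $(x,p)$ at an apex to their values when the trajectory has descended to the height $y$. It preserves $dx\wedge dp$. As long as the first entry of its derivative at $z$ is nonzero, we write that derivative as
\begin{equation}\label{ABZ}
\begin{pmatrix}A&0\\AZ&1/A\end{pmatrix}\begin{pmatrix}1&B\\0&1\end{pmatrix}.
\end{equation}
Put $\rho=\sqrt{\zeta^2+y^2}$ and $\kappa=\frac14\int_0^\infty(1+u^2)^{-5/4}du$.

\begin{Lem}\label{fall}
We have
\begin{equation}\label{zeta}
\zeta=X+\tfrac\pi2\ve s+o(\ve).
\end{equation}
For $0\le y\le1/2$ with $\rho>0$ we have $|x-\zeta|\le2\ve y$, $A>0$, and
\begin{equation}\label{AB}
|\log A|\le C\ve+C\ve^2|\log\rho|,\qquad B=\tfrac\pi2\ve(1-3s^2)+o(\ve)+O(\ve y).
\end{equation}
If $\zeta\ne0$, then at $y=0$
\begin{equation}\label{kick}
p-s=-\ve\,(2\kappa+o(1))\,|\zeta|^{-1/2}\sgn\zeta,\qquad Z=\ve\,(\kappa+o(1))\,|\zeta|^{-3/2}.
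\end{equation}
\end{Lem}

\Pf Let $w=|v|=\sqrt{E+1/r-p^2}$. Down to the height $1/2$ the map is analytic in $(x,p,E,\ve)$ and is the identity for $\ve=0$. So at that height $x-X$, $p-s$, $A-1$ and $Z$ are $O(\ve)$. Up to an error $O(\ve^2)$ in $C^1$, the increment of $x$ is $\ve p\int dy/w$. Here the integral runs from $1/2$ to the apex, with $x,p$ frozen.

Below the height $1/2$ we use $-y$ as time. Then
\[
\dot x=-\ve w_p=\ve p/w,\qquad \dot p=\ve w_x=-\ve x/(2r^3w).
\]
Fix a large $K$ and let $\ve$ be small. As long as $|x|\le1/4$ and $|p-s|\le K\ve r^{-1/2}$, we have
\[
rw^2=1-r-r(p^2-s^2)=1-r+O(K\ve)\ge1/3 .
\]
Hence $|\dot x|\le2\ve$ and $|\dot p|\le\ve r^{-3/2}$. The first bound gives $r(y')\ge(|x(y)|+y')/2$ for $y'\ge y$. Integrating the second we get $|p-s|\le C\ve r^{-1/2}$ with $C$ independent of $K$. So for $K>C$ both assumptions persist for all $y>0$. In particular $|x-\zeta|\le2\ve y$.

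It follows that $r=\rho(1+O(\ve))$ and $x/r=\zeta/\rho+O(\ve)$. Differentiating $w$ we obtain
\begin{align*}
w_x&=\rho^{-3/2}\Big(-\frac\zeta{2\rho}+O(\ve+\rho)\Big),& w_{xp}&=O(\rho^{-1/2}+\ve\rho^{-1}),\\
w_{xx}&=\rho^{-5/2}\Big(\frac{5\zeta^2}{4\rho^2}-\frac12+O(\ve+\rho)\Big),& w_{pp}&=O(\rho^{1/2}).
\end{align*}
Integration of $\ve w_x$ gives the first formula in (\ref{kick}).

The variational equations are
\[
\dot Z=\ve(w_{xx}+2w_{xp}Z+w_{pp}Z^2),\quad \frac{\dot A}A=-\ve(w_{xp}+w_{pp}Z),\quad \dot B=-\frac{\ve w_{pp}}{A^2}.
\]
While $|Z|\le K\ve\rho^{-3/2}$, the two terms with $Z$ in the first bracket are $O(K^2\ve\rho^{-5/2})$. As before, this bound on $Z$ persists if $K$ is large and $\ve$ is small. Then $\dot A/A=O(\ve\rho^{-1/2}+\ve^2\rho^{-1})$, which proves the claims about $A$. The second formula in (\ref{kick}) follows by integrating $\dot Z$, because
\[
\int_0^\infty(1+u^2)^{-9/4}du=\frac35\cdot4\kappa,\qquad \Big(\frac54\cdot\frac35-\frac12\Big)4\kappa=\kappa .
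\]

Finally, $\dot x/\ve$ and $\dot B/\ve$ are uniformly bounded. As $X,\ve\to0$ they converge, uniformly for $y$ bounded away from zero, to the values of $p/w$ and $\partial_p(p/w)$ at $x=0$, $p=s$. Add the contribution of the heights above $1/2$. We see that $(\zeta-X)/\ve=T(s)+o(1)$ and $B/\ve=T'(s)+o(1)+O(y)$, where
\[
T(p)=p\int_0^{1/(p^2-E)}\frac{dy}{\sqrt{E-p^2+1/y}}=\frac\pi2\,p\,(p^2-E)^{-3/2}.
\]
Since $s^2-E=1$, this gives (\ref{zeta}) and the formula for $B$. \done

\item {\bf The region $|X|<X_*$.}

Put $\nu(X)=2X+\lambda(X)$. Then $|\nu(X)|\le3|X|$, and $\nu'=2+\delta+o(1)$ near zero. In the coordinates $(x,p)$ and the units of $z$, our frame is $e_1=(1,0)$, $e_2=(-\nu(X)s,1)$. So if we use this frame at the apex, (\ref{ABZ}) holds with $B$ replaced by $\beta=B-\nu(X)s$. By (\ref{zeta}) and (\ref{AB}),
\begin{equation}\label{beta}
\beta=-\nu(\zeta)s+\theta,\qquad \theta=\tfrac\pi2\ve(1-s^2+\delta s^2)+o(\ve)+O(\ve y).
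\end{equation}
Thus $\delta\ve\le\theta\le2\ve$ for small $y$. The purpose of the tilt $\lambda$ is to keep this lower bound as $s\to\pm1$.

Now let $z\notin\Gamma$ and take $y=0$. The passage from the axis to $\bar z$ is the time reversal of the fall from $R\bar z$. We have $|\bar X|\le2X_*$, since otherwise (\ref{regular}) applied to $R\bar z$ would give $|X|>X_*$. So Lemma \ref{fall} applies to $R\bar z$. Denote the resulting quantities by $\bar\zeta,\bar A,\bar Z,\bar\beta,\bar\theta$. Then
\begin{equation}\label{out}
\bar\zeta=\tau^2\zeta,\qquad \bar X=\bar\zeta+\tfrac\pi2\ve\bar s+o(\ve),\qquad \bar\beta=\nu(\bar\zeta)\bar s+\bar\theta .
\end{equation}
Apply (\ref{kick}) to both halves of the passage and return to the energy $-1$. This gives
\begin{equation}\label{total}
\bar p-p=-\ve\,(4\kappa+o(1))\,|x_1|^{-1/2}\sgn x_1 .
\end{equation}
Since $|\bar\sigma-\sigma|\le|\bar p-p|$, it follows that
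\begin{equation}\label{roots}
\big|\,|\bar\zeta|^{1/2}-|\zeta|^{1/2}\big|\le C\ve .
\end{equation}

Time reversal acts by $\operatorname{diag}(1,-1)$, both on $(x,p)$ and on the frame. The change from the units of $z$ to those of $\bar z$ is $\operatorname{diag}(\tau^2,1/\tau)$. Therefore the matrix of $DF$ is
\[
\begin{pmatrix}1&\bar\beta\\0&1\end{pmatrix}
\begin{pmatrix}1/\bar A&0\\ \bar A\bar Z&\bar A\end{pmatrix}
\begin{pmatrix}\tau^2&0\\0&1/\tau\end{pmatrix}
\begin{pmatrix}A&0\\AZ&1/A\end{pmatrix}
\begin{pmatrix}1&\beta\\0&1\end{pmatrix}.
\]
With $a_0=\tau^2A/\bar A$ and $d_0=\bar A/(\tau A)$, its entries are
\begin{align*}
a&=a_0+c\bar\beta,& b&=a_0\beta+d_0\bar\beta+c\beta\bar\beta,\\
c&=A\bar A(\tau^2\bar Z+Z/\tau)>0,& d&=d_0+c\beta .
\end{align*}

{\it Case 1:} $|\zeta|\le\delta\ve/10$. By (\ref{roots}), $|\bar\zeta|\le\delta\ve/6$. Hence $\beta,\bar\beta\ge\delta\ve/2$, and all entries are positive. Moreover, by Lemma \ref{fall},
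\[
bc/\tau\ge A^2Z\beta\ge C^{-1}\ve^2|\zeta|^{C\ve^2-3/2}\ge\ve^2/C .
\]

{\it Case 2:} $|\zeta|>\delta\ve/10$. Put $h=\ve|\zeta|^{-1/2}$. Then $h=O(\sqrt\ve)$ and $h|\zeta|=o(\ve)$. By (\ref{total}), $|\bar p-p|\le Ch\sigma$. So $\bar\ell-\ell$, $\bar s-s$ and $\tau-1$ are $O(h)$. By (\ref{AB}), $A,\bar A=1+O(\ve)$. Also $\beta,\bar\beta=O(|\zeta|)$, and $c$ is comparable to $h/|\zeta|$. Therefore $a,d=1+O(h)$ and
\[
b=\beta+\bar\beta+O(h|\zeta|)=\theta+\bar\theta+O(h|\zeta|)\ge\delta\ve .
\]
Again all entries are positive and $bc/\tau\ge\ve^2/C$. Proposition \ref{cone} is proved. \done

\item {\bf Monotonicity.}

Put
\[
\xi=\sigma^\delta X\exp\int_0^{|X|}\Big(\frac1{j(u)}-1\Big)\frac{du}u .
\]
By Lemma \ref{action} the integral converges at $0$ and diverges at $1$. The form $d\xi$ is a positive continuous multiple of $\alpha$. So $(\xi,\ell)$ is a $C^1$ diffeomorphism of $M$ onto $\R^2$.

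Write $z\le z'$ if both of these coordinates of $z$ are at most those of $z'$, and $z\ll z'$ if both inequalities are strict. The {\it box} of such a pair is $\{z'':z\le z''\le z'\}$. A curve is {\it increasing} if both coordinates are nondecreasing along it, and {\it decreasing} if its image under $R$ is increasing.

\begin{Lem}\label{order}
Let $z\le z'$ and $z\ne z'$. If $x_1(z)\ge0$, then $x_1(z')>0$. If both points lie in $M_+$, or both in $M_-$, then so does their box, and $Fz\ll Fz'$.
\end{Lem}

\Pf The function $x_1$ is continuous. At points of $\Gamma$ this follows from $|x-\zeta|\le2\ve y$. Restrict $x_1$ to the straight segment from $z$ to $z'$ in the coordinates $(\xi,\ell)$.

Where $x_1$ is small and nonzero it is strictly increasing, because $A>0$ and $\beta>0$ there. So it is positive after its zeros and negative before them, and its zero set is connected.

Suppose that the zero set is a nondegenerate segment. Consider the abscissa at a small height $y$ along that segment. By (\ref{AB}) and (\ref{beta}) its derivative is at least a constant times $y^{C\ve^2}$. But the abscissa itself is $O(y)$, which is a contradiction as $y\to0$.

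This proves the first claim and the claim about the box. The last claim follows by integrating $DF$ along the segment and using Proposition \ref{cone}. \done

In particular $\Gamma$ meets each line $\ell={\rm const}$ at most once, so $m(\Gamma)=0$.

\item {\bf Long blocks.}

\begin{Lem}\label{ends}
\begin{enumerate}
\item[(a)] If $X\ge0$ and $\ell\ge2$, then $z\in M_+$, $\bar X>0$ and $\bar\ell\ge\ell-1$.
\item[(b)] If $X\ge1/2$, then $z\in M_+$ and $1-\bar X\le2(1-X)$.
\item[(c)] If $z\in M_+$ tends to a point of $\Gamma$, then $\bar\ell\to-\infty$ and eventually $\bar X<0$.
\end{enumerate}
\end{Lem}

\Pf For $X\ge X_*$, (a) and (b) follow from (\ref{regular}). In the remaining case of (a), (\ref{zeta}) gives $\zeta\ge\ve$. So Case 2 applies, $\bar\ell=\ell+O(\sqrt\ve)$, and $\bar X>0$ by (\ref{out}).

In (c), (\ref{total}) gives $\bar\ell\to-\infty$. Eventually $\bar\zeta=O(\ve^2)$ by (\ref{roots}), and then $\bar X<0$ by (\ref{out}). \done

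From now on $X_*$ and $\ve$ are fixed, and constants may depend on them.

Let $n(z)$ be the length of the first block of the future word, with $n=0$ on $\Gamma$. Iterating (a) and (b) and using the symmetries we get
\begin{equation}\label{blocks}
\log\frac1{1-|X|}\le1+n(z),\qquad
|\ell|\le\begin{cases}2+n(z),&X\ell\ge0,\\ 2+n(Rz),&X\ell\le0.\end{cases}
\end{equation}

\item {\bf Proof of Theorem \ref{coding}.}

We claim that distinct points $z\le z'$ have different future words. If they had the same finite word, their iterates would give two comparable points of $\Gamma$, contrary to Lemma \ref{order}.

For infinite words, let $\Pi$ be the set of pairs $z\ll z'$ with the same infinite future. It is mapped into itself by $F\times F$. For a pair in $\Pi$, the image of its box is a compact subset of the box of $(Fz,Fz')$ which misses two corners. So the area of the box is a bounded function on $\Pi$ which strictly increases under $F\times F$. As $F\times F$ preserves the finite measure $m\times m$, the set $\Pi$ is null. On the other hand, if distinct points $z\le z'$ had the same infinite future, then all points of the box of $Fz\ll Fz'$ would share one future. Then $\Pi$ would have positive measure. The claim follows.

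If the future of $z$ were $+++\ldots$, every $z'\ge z$ would have the same future, by Lemma \ref{order}. Hence, by symmetry, infinite blocks do not occur. So $G$ takes values in the open square and determines both words. Any two points of $M$ are either comparable or have comparable images under $R$. Therefore $G$ is injective.

The function $g$ is clearly continuous at points with infinite future. Let $F^kz\in\Gamma$. Points close to $z$ have the same first $k$ symbols. By Lemma \ref{ends}(c) and (\ref{blocks}), their words then either stop, or continue with one sign followed by a long block of the opposite sign. The length of that block tends to infinity as the point approaches $z$. So $g$ is continuous at $z$ as well.

By invariance of domain $G$ is open. Since $|g|\ge1-2^{1-n(z)}$, the bounds (\ref{blocks}) show that $G$ is a proper map into the open square. Hence it is onto, and it is a homeomorphism.

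Fixed points of $F^n$ correspond to nonconstant $n$-periodic sequences. They are hyperbolic because a positive matrix of determinant one has trace greater than two. \done

\item {\bf Markov property.}

Call a curve {\it full} if it is the graph of a continuous strictly increasing function $\xi(\ell)$, $\ell\in\R$, which changes sign.

\begin{Lem}\label{markov}
If $W$ is full, then $F(W\cap M_+)$ and $F(W\cap M_-)$ are full.
\end{Lem}

\Pf By Lemmas \ref{ends}(a) and \ref{order}, $W$ meets $\Gamma$ once, and $W\cap M_+$ is the part above that point. Both coordinates increase strictly along its image. At the upper end $\bar\ell\to\infty$ and $\bar X>0$, by Lemma \ref{ends}(a). At the lower end $\bar\ell\to-\infty$ and $\bar X<0$, by Lemma \ref{ends}(c). The case of $M_-$ is symmetric. \done

\end{enumerate}

\section{Cantor rectangles of admissible strings. Reduction of Theorem \ref{ergodic} to a distortion estimate.}

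We write $z_t=F^tz$ and $P_t=P(z_t)$ for integer $t$.

\begin{enumerate}

\item {\bf Expansion.}

Let $Q=\sigma^{-1}\alpha\,d\ell$. This quadratic form is the product of the two components $V_1,V_2$ of a vector $V$ in the frame $\sqrt\sigma e_1,\sqrt\sigma e_2$. Since $\det P=1$,
\begin{equation}\label{Q}
Q(DF\,V)-Q(V)=P_{11}P_{21}V_1^2+2P_{12}P_{21}V_1V_2+P_{12}P_{22}V_2^2 .
\end{equation}
The right side is positive definite, with determinant $P_{12}P_{21}$. We denote it by $\|V\|^2$.

If $Q(V)\ge0$, then $Q(DF\,V)\ge(1+2P_{12}P_{21})Q(V)$. Similarly, if $Q(DF\,V)\le0$, then $|Q(V)|\ge(1+2P_{12}P_{21})|Q(DF\,V)|$. By (\ref{strict}) and (\ref{blocks}) there is $\Lambda>1$ such that
\begin{equation}\label{Lambda}
1+2P_{12}P_{21}\ge\Lambda^2\qquad\text{wherever }\omega_0\ne\omega_1 .
\end{equation}

For a $C^1$ curve $W$ put $|W|_Q=\int_W\sqrt{|Q|}$. On an increasing curve $\sqrt Q\le\sigma^{-1/2}(dX+2\,d\ell)$. Integrate the first term by parts, using that $|X|<1$ and that $\ell$ is monotone. We get a constant $L$ such that
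\begin{equation}\label{L}
|W|_Q\le L\qquad\text{for every increasing or decreasing curve }W.
\end{equation}

\item {\bf Coordinates on cylinders.}

Put $u=\operatorname{artanh}X-\ell$. On a level curve of $u$ we have $\alpha=(1-X^2+\lambda s)\,d\ell$. Since $|\lambda|\le(1-X^2)/2$, these curves are full. By Lemma \ref{markov} the map
\begin{equation}\label{Theta}
z\mapsto\big(u(z_{-n}),\,\omega_{-n}\ldots\omega_{-1}\,;\ \omega_0\ldots\omega_{n-1},\,\ell(z_n)\big)
\end{equation}
is a bijection from its domain, which has full measure, onto $\R\times\{\pm\}^{2n}\times\R$.

Differentiate $\ell(z_n)$ along a level curve of $u(z_{-n})$. We find that the Jacobian of (\ref{Theta}) with respect to $dx\wedge dp$ is
\begin{equation}\label{J}
J_n(z)=\sqrt{\sigma(z_n)}\ (0,1)\,P_{n-1}\cdots P_{-n}\,q(z_{-n}),
\end{equation}
where $q$ is the positive column vector
\[
q=\frac{\sqrt\sigma}{1-X^2}\begin{pmatrix}1-X^2+\lambda s\\1\end{pmatrix}.
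\]

\item {\bf Depth.}

Define the {\it depth} of $z\in M\setminus\Gamma$ by
\[
D(z)=1+\log\frac{\sigma(z)\,\sigma(Fz)}{1-X^2}.
\]
It is integrable with respect to $m$.

\begin{Lem}\label{depth}
There is $C_1$ such that the entries of $P$ lie between $e^{-C_1D}$ and $e^{C_1D}$, and
\[
|d\phi(V)|\le e^{C_1D}\|V\|
\]
whenever $\phi$ is $D$ or the logarithm of an entry of $P$ or $q$.
\end{Lem}

\Pf We use the variables $(x/r,\,y/r,\,\sqrt r\,p,\,\sqrt r\,v)$ and the time $\int r^{-3/2}dt$ of McGehee \cite{Mc}. They are invariant under (\ref{scale}). The variables are bounded by one, and (\ref{ode}) becomes a polynomial system in them. At an apex they equal $(X,\pm\sqrt{1-X^2},s,0)$.

For $|X|\ge X_*$ the new time from $z$ to $Fz$ is bounded. For $|X|<X_*$, the proof of Lemma \ref{fall} shows that each half of the passage takes at most $C+C\int_0^{1/2}dy/\rho$. By (\ref{total}), $|\zeta|,|\bar\zeta|\ge|x_1|\ge e^{-CD}$. So in both cases the time is at most $CD$.

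The section $v=0$ is crossed at $Fz$ with speed $\sqrt{1-\bar X^2}$. This is at least $e^{-CD}$, by (\ref{regular}) or by $|\bar X|\le2X_*$. Gronwall's inequality and the implicit function theorem now bound the first and second derivatives of $F$ by $e^{CD}$. This holds in the coordinates $(X,s)$, and hence in $(X,\ell)$.

Since $\lambda$ is $C^1$ on $[-1,1]$, the entries of $P$ and their gradients are at most $e^{CD}$. The lower bounds for the entries follow from (\ref{strict}) and $P_{11}P_{22}\ge1$. Hence the gradient of each $\phi$ is at most $e^{CD}$. Finally, by (\ref{Q}), the Euclidean length of $V$ is at most $e^{CD}\|V\|$. \done

\item {\bf Admissible strings and Cantor rectangles.}

Fix $0<\gamma\le1$ with $e^{3C_1\gamma}\le\Lambda^{1/2}$. An infinite word is determined by its first sign and the string $i_1i_2\ldots$ of the lengths of its blocks. For $N\ge2$ we call it {\it $N$-admissible} if
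\begin{equation}\label{adm}
i_k\le N+\gamma k\qquad\text{for all }k\ge1 .
\end{equation}
This is our form of condition A1 in \cite{JS}. There an index is compared with the sum of the preceding ones, because contraction is exponential in that sum. The contraction provided by (\ref{Lambda}) is exponential in their number.

Let $\cC_N$ be the set of points whose past and future are both $N$-admissible. By Theorem \ref{coding}, $G(\cC_N)$ is the square of a Cantor set.

\begin{Lem}\label{full}
The sets $\cC_N$ increase to a set of full measure.
\end{Lem}

\Pf Almost every point has infinite words, and so enters $Y=\{\omega_{-1}\ne\omega_0\}$. On $Y$ the function $i_1$ is the first return time, which is integrable by Kac's lemma. The first return map preserves $m|_Y$ and shifts the string $(i_k)$. Hence $\sum_km(Y\cap\{i_k>\gamma k\})<\infty$. By the Borel--Cantelli lemma almost every future is admissible for some $N$. For the past apply $R$. \done

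Let $k(t)$ be the number of the block containing $\omega_t$. It is counted in the future word if $t\ge0$, and in the past word if $t<0$. On $\cC_N$ we have $k(t)\to\infty$ uniformly as $|t|\to\infty$. The blocks of the two-sided sequence which contain $\omega_{t-1},\omega_t,\omega_{t+1}$ have length at most $3N+\gamma k(t)$. So (\ref{blocks}) gives
\begin{equation}\label{admdepth}
D(z_t)\le15N+3\gamma k(t)\qquad\text{for }z\in\cC_N .
\end{equation}

\item {\bf Distortion on admissible strings.}

Let $|\cdot|$ denote the sum of the entries of a positive vector. For $n>t_0\geq1$ put
\begin{align*}
J_n^+(z)&=\sqrt{\sigma(z_n)}\ \big|(0,1)P_{n-1}\cdots P_{t_0}\big|,\\
J_n^-(z)&=\big|P_{-t_0-1}\cdots P_{-n}\,q(z_{-n})\big| .
\end{align*}
The sign $\asymp$ will mean equality up to a factor which is bounded above and below in terms of $N$.

\begin{Prop}\label{distortion}
For every $N$ there is $t_0$ with the following property. Let $z\in\cC_N$ and $n>t_0$.
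\begin{enumerate}
\item[(a)] If $z'$ has the same symbols $\omega_0,\ldots,\omega_{n-1}$ as $z$, and $\ell(z'_n)=\ell(z_n)$, then $J_n^+(z')\asymp J_n^+(z)$.
\item[(b)] If $z'$ has the same symbols $\omega_{-n},\ldots,\omega_{-1}$ as $z$, and $u(z'_{-n})=u(z_{-n})$, then $J_n^-(z')\asymp J_n^-(z)$.
\end{enumerate}
\end{Prop}

\Pf In (a), join $z_n$ to $z'_n$ by a segment $W_n$ of a line $\ell={\rm const}$. Apply Lemma \ref{order} repeatedly to $RW_n$. It shows that $W_t=F^{t-n}W_n$, $0\le t<n$, are decreasing curves on which the prescribed symbols are constant. There are $k(t)-1$ changes of sign among $\omega_0,\ldots,\omega_t$. So by (\ref{Lambda}) and (\ref{L}), $|W_t|_Q\le L\Lambda^{1-k(t)}$. On tangent vectors of $W_t$ we have $\|V\|^2\le|Q(V)|$.

In (b), join $z_{-n}$ to $z'_{-n}$ by an arc $W_{-n}$ of a level curve of $u$. Its images $W_t$, $-n\le t\le0$, are increasing. For $t<0$ we get in the same way $|W_{t+1}|_Q\le L\Lambda^{2-k(t)}$. On tangent vectors of $W_t$ we have $\|V\|^2\le Q(DF\,V)$.

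In both cases the length $L_t$ of $W_t$ in the norm $\|\cdot\|$ is at most $L\Lambda^{2-k(t)}$. By (\ref{admdepth}) and the choice of $\gamma$,
\[
e^{C_1D(z_t)}L_t\le C(N)\Lambda^{-k(t)/2}.
\]
Choose $t_0$ so that the right side is at most $1/(2C_1)$ for $|t|\ge t_0$, and consider such $t$.

By Lemma \ref{depth}, the variation of $e^{-C_1D}$ along $W_t$ is at most $C_1L_t\le\frac12e^{-C_1D(z_t)}$. Hence $e^{C_1D}\le2e^{C_1D(z_t)}$ on all of $W_t$. By the same lemma, the logarithm of every entry of $P$ and $q$ varies along $W_t$ by at most $2C(N)\Lambda^{-k(t)/2}$. These bounds are summable, since
\[
\sum_t\Lambda^{-k(t)/2}\le2\sum_{k\ge1}(N+\gamma k)\Lambda^{-k/2}<\infty .
\]
The quantities $J_n^\pm$ are sums of products of positive entries, one entry from each factor. So each of these products changes by a bounded factor, and the proposition follows. \done

\item {\bf Product structure of the measure.}

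Let $[z,z']$ be the point with the past of $z$ and the future of $z'$. Consider the involution
\[
S(z,z')=\big([z,z'],[z',z]\big)
\]
of $M\times M$, and write $m^2=m\times m$. As in the classical proof of absolute continuity \cite{AS}, we approximate $S$ by maps with bounded Jacobians.

Let $[z,z']_n$ be the point which takes the first half of its coordinates (\ref{Theta}) from $z$ and the second half from $z'$. Let $S_n$ be the corresponding involution. Since $G$ is a homeomorphism, $S_n\to S$ pointwise on $\cC_N^2$. The map $S_n$ only permutes coordinates. So its Jacobian with respect to $m^2$ is
\begin{equation}\label{ratio}
\frac{J_n(z)\,J_n(z')}{J_n([z,z']_n)\,J_n([z',z]_n)} .
\end{equation}

Let $z,z'\in\cC_N$, and let $n$ be large in terms of $N$. By (\ref{blocks}), the four points in (\ref{ratio}) have bounded depth at the times $|t|\le t_0$. So the entries of $P_{t_0-1}\cdots P_{-t_0}$ are $\asymp1$, and (\ref{J}) gives $J_n\asymp J_n^-J_n^+$ at each of these points. By Proposition \ref{distortion},
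\[
J_n([z,z']_n)\asymp J_n^-(z)J_n^+(z'),\qquad J_n([z',z]_n)\asymp J_n^-(z')J_n^+(z).
\]
Therefore (\ref{ratio}) is $\asymp1$. It follows that for every open $O\subset M\times M$
\[
m^2(\cC_N^2\cap S_n^{-1}O)\le C(N)\,m^2(O).
\]
By Fatou's lemma the same bound holds for $S$. By outer regularity it extends to Borel sets.

Lemma \ref{full} now shows that $S_*m^2$ is absolutely continuous with respect to $m^2$. Since $S$ is an involution, the two measures are equivalent. Their projections to the first factor are the product of the past and future marginals of $m$, and $m$ itself. This proves the first statement of Theorem \ref{ergodic}.

\item {\bf End of the proof of Theorem \ref{ergodic}.}

The passage from product structure to the Bernoulli property is due to Ledrappier \cite{Le}. We include the short argument. By Theorem \ref{coding}, $\{M_+,M_-\}$ is a generator. For a finite generator, the past tail and the future tail both coincide mod $0$ with the Pinsker algebra \cite{RS}.

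Let $U$ belong to this algebra. It agrees mod $0$ with a past event $U^-$ and with a future event $U^+$. The set $U^-\setminus U^+$ is null for $m$, and hence for the product of the marginals. So $m(U)(1-m(U))=0$, and both tails are trivial.

Let $\varphi$ be the density of $m$ with respect to the product of the marginals. Consider the joint law of $(\omega_t)_{t<-n}$ and $(\omega_t)_{t\ge n}$. Its density with respect to the product of the two laws is the conditional expectation of $\varphi$ given these symbols, taken in the product measure. It tends to $1$ in $L^1$. To see this, approximate $\varphi$ by finite sums of products of a past and a future function, and apply the reverse martingale theorem to each factor. This means that the generator is weakly Bernoulli. A system with a weakly Bernoulli generator is isomorphic to a Bernoulli shift \cite{FO}.

By Lemma \ref{depth} the logarithm of the norm of $P$ is integrable. By (\ref{Lambda}) and the ergodic theorem, the top Lyapunov exponent is at least $m\{\omega_0\ne\omega_1\}\log\Lambda>0$. The other exponent is its negative.

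Up to a null set, the flow with the Liouville measure is a suspension with bounded roof over the apexes with $y>0$. The return map to these apexes is $F^2$, which is ergodic and has positive entropy. So the flow is ergodic, and its entropy is positive by Abramov's formula. \done

\item {\bf Concluding remarks.}

The size of $\mu$ is used only in estimates for a single passage from one apex to the next. An explicit value of $\mu_0$ would require effective versions of those estimates.

The Cantor rectangles of \cite{JS} also yield exponential decay of correlations, because their return times have exponential tails. We have not estimated the return times to $\cC_N$, and we obtain no rate of mixing.

\end{enumerate}

\end{document}
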